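\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title[Boundary null controllability with fewer controls]
{Boundary null controllability with fewer controls on real analytic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that several parabolic problems on a real analytic domain can be driven to rest from an arbitrarily small part of a connected boundary, although only some of the boundary data are controlled. For heat equations coupled by a constant matrix, null controllability is proved to be equivalent to Fattorini's spectral condition, in every dimension and without any geometric control condition. We also treat the Stokes and Navier--Stokes systems with tangential controls, and polyharmonic heat equations with one scalar control. The proofs combine a lifting argument, the analytic continuation of eigenfunctions across the boundary, and Rellich identities.
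\end{abstract}

\maketitle

\section{Introduction}
A basic question about diffusion processes is how many controls they need and where these have to be placed. A single heat equation can be driven to zero in any time from any open part of the boundary \cite{FI}, \cite{LR}. Much less is known when only some of the boundary data can be controlled. We study three problems of this kind. Let $\Omega\subset\mathbb R^n$, $n\geq2$, be a bounded real analytic domain with outer unit normal $\nu$, and let $\Gamma\subset\partial\Omega$ be measurable. The first problem is the system of $N$ heat equations with $N'$ controls
\begin{equation}
\left\{\begin{array}{ll}
\partial_ty-\triangle y=My\quad&\mbox{in }\Omega\times(0,T),\medskip\\
y=Bf\,1_\Gamma&\mbox{on }\partial\Omega\times(0,T),
\end{array}\right.
\label{heat}
\end{equation}
where $M\in\mathbb R^{N\times N}$ and $B\in\mathbb R^{N\times N'}$. The case of interest is $N'<N$. The second is the Stokes system with a tangential control
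\begin{equation}
\left\{\begin{array}{ll}
\partial_ty-\triangle y+\nabla\pi=0,\quad \dv y=0\quad&\mbox{in }\Omega\times(0,T),\medskip\\
y=f\,1_\Gamma,\quad f\cdot\nu=0&\mbox{on }\partial\Omega\times(0,T),
\end{array}\right.
\label{stokes}
\end{equation}
in which a piece of the wall slides and no fluid passes through it. The third is the polyharmonic heat equation with one scalar control
\begin{equation}
\left\{\begin{array}{ll}
\partial_ty+(-\triangle)^my=0&\mbox{in }\Omega\times(0,T),\medskip\\
y=\cdots=\partial_\nu^{m-2}y=0,\quad\partial_\nu^{m-1}y=f\,1_\Gamma\quad&\mbox{on }\partial\Omega\times(0,T),
\end{array}\right.
\label{poly}
\end{equation}
where $m\geq2$. Such a problem is \emph{null controllable at time $T$} if for every initial value $y_0$ there is a control $f\in L^2(\Gamma\times(0,T))$ with $y(T)=0$.

Let us recall what is known for (\ref{heat}). If the control acts on an open subset of $\Omega$ instead, null controllability is equivalent to the Kalman condition
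\begin{equation}
\rank\,[B,MB,\dots,M^{N-1}B]=N,
\label{kalman}
\end{equation}
see \cite{ABDG}. Boundary controls behave differently. In dimension one the problem was solved by the method of moments, for two equations by Fern\'andez-Cara, Gonz\'alez-Burgos and de Teresa \cite{FGT}, and in general by Ammar-Khodja, Benabdallah, Gonz\'alez-Burgos and de Teresa \cite{ABGT1}. The higher dimensional case is among the open problems discussed in the survey \cite{ABGT2}. Alabau-Boussouira and L\'eautaud \cite{AL} and Alabau-Boussouira \cite{Al} treated certain symmetric and cascade couplings by comparison with wave equations. This requires $\Gamma$ to satisfy a geometric control condition, so $\Gamma$ has to be large. Benabdallah, Boyer, Gonz\'alez-Burgos and Olive \cite{BBGO} removed that condition in cylinders, where the variables separate. See \cite{AB} and the recent discussion in \cite{LPT} for further work in product geometries. Approximate controllability in general domains was studied by Olive \cite{Ol}. To our knowledge, these results leave open even the case of two equations in cascade, on an ellipse, controlled from a short arc.

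The situation for (\ref{stokes}) and (\ref{poly}) is similar. The Stokes system, and the Navier--Stokes system near a trajectory, can be controlled from any open part of the boundary if all components of the velocity are used \cite{FGIP}. The number of components can be reduced for interior controls \cite{CG}, \cite{CL}. Tangential boundary controls have been studied for stabilization, see e.g. \cite{BLT}. For fourth order equations, null controllability from interior sets was proved in \cite{GK}, \cite{LRR}, \cite{ZR}. Escauriaza, Montaner and Zhang \cite{EMZ} obtained boundary controls on measurable sets in the analytic setting, acting on both boundary conditions.

The three problems share one difficulty. Enlarging the domain beyond $\Gamma$ and using an interior control produces controls in all of the boundary data. In dual terms, only a part of the Cauchy data of the adjoint solution is known on $\Gamma$. Thus there is no local unique continuation from $\Gamma$ into $\Omega$, and the usual Carleman estimates do not apply.

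We propagate the observation along the boundary instead. The main tool comes from the work of Lin and Zhu \cite{LZ} on nodal sets. They removed the eigenvalue from a boundary value problem by adding variables, and then used the analyticity theorem of Morrey and Nirenberg to continue the eigenfunctions across $\partial\Omega$. The continuation reaches a distance independent of the eigenvalue, and its growth is exponential in the frequency. The parabolic decay dominates this growth. Hence the observed trace is analytic on $\partial\Omega$ with good bounds, and its smallness spreads from $\Gamma$ to a whole boundary component. There a Rellich identity, which involves exactly the observed trace, makes up for the missing Cauchy data.

Several other ingredients are borrowed as well. The combination of analytic propagation of smallness with a telescoping series is due to \cite{AEWZ}, \cite{EMZ}, following \cite{Mi}, \cite{PW}. The multiplier method is classical \cite{Li}, and was used for the Stokes system in \cite{Ch}. We pass from wave equations to parabolic equations by the transmutation of Ervedoza and Zuazua \cite{EZ}. Kalman conditions for coupled wave equations were studied in \cite{LL}.

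Let $\Sigma$ be the union of the connected components of $\partial\Omega$ in which $\Gamma$ has positive surface measure. We assume throughout that, for some $x_0\in\mathbb R^n$,
\begin{equation}
(x-x_0)\cdot\nu\leq0\quad\mbox{on }\partial\Omega\setminus\Sigma.
\label{geo}
\end{equation}
If $\partial\Omega$ is connected, (\ref{geo}) only says that $\Gamma$ has positive measure. In general it holds as soon as $\Gamma$ has positive measure in each component. We write $M^*$, $B^*$ for the transposed matrices.

\begin{theorem}
The following statements are equivalent.
\begin{itemize}
\item[(a)] The system (\ref{heat}) is null controllable at some time $T>0$.
\item[(b)] If $z\in\mathbb C$ and $\phi\in H^1_0(\Omega;\mathbb C^N)$ satisfy $-\triangle\phi-M^*\phi=z\phi$ in $\Omega$ and $B^*\partial_\nu\phi=0$ almost everywhere on $\Gamma$, then $\phi=0$.
\item[(c)] There is a constant $C$ such that, for every $T>0$ and $y_0\in L^2(\Omega)^N$, some control $f$ gives $y(T)=0$ and satisfies
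\begin{equation}
\|f\|_{L^\infty(\Gamma\times(0,T))}\leq Ce^{C/T}\|y_0\|_{L^2(\Omega)}.
\label{cost}
\end{equation}
\end{itemize}
\label{th1}
\end{theorem}

Condition (b) is Fattorini's criterion for approximate controllability, see \cite{Fa}, \cite{Ol}. In the absence of resonances it reduces to (\ref{kalman}), see Corollary \ref{cor1}. In particular, a cascade of any number of heat equations is null controllable by one scalar control on any set of positive measure in a connected analytic boundary.

The proof of Theorem \ref{th1} also serves for the other two problems, where no spectral condition is needed. Let $H$ be the closure in $L^2(\Omega)^n$ of the smooth, compactly supported, divergence free fields.

\begin{theorem}
There is a constant $C$ such that, for every $T>0$ and $y_0\in H$, some tangential control $f$ satisfying (\ref{cost}) drives the solution of (\ref{stokes}) to $y(T)=0$.
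\label{th2}
\end{theorem}

As a consequence, the Navier--Stokes system in dimensions two and three is locally null controllable by tangential controls, see Corollary \ref{cor2}.

\begin{theorem}
Let $m\geq2$. There is a constant $C$ such that, for every $T>0$ and $y_0\in L^2(\Omega)$, some scalar control $f$ satisfying (\ref{cost}) drives the solution of (\ref{poly}) to $y(T)=0$.
\label{th3}
\end{theorem}

The analyticity of $\partial\Omega$ and the condition (\ref{geo}) are used in an essential way. We do not know whether the theorems hold for every smooth domain and every open set $\Gamma$.

The paper is arranged as follows. In Section 2 we continue the eigenfunctions analytically, propagate smallness along the boundary, prove observability from $\Sigma$, and deduce Theorem \ref{th1}. Section 3 treats the Stokes and Navier--Stokes systems, which need a new lifting because of the pressure. Section 4 treats polyharmonic equations. Positive constants $c$, $C$, $C_i$ may depend on $\Omega$, $\Gamma$, $M$, $B$ and $m$, but not on the time, the eigenvalue or the solution. The norm and the Hermitian product of $L^2(\Omega)$ are denoted by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. A dot denotes the bilinear product of vectors.

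\section{Boundary controllability of coupled heat equations}
In this section $A$ is the Dirichlet Laplacian $-\triangle$ and $\cC u=\partial_\nu u|_{\partial\Omega}$. Let $e_j$ be a real orthonormal basis of eigenfunctions of $A$, with eigenvalues $0<\lambda_1\leq\lambda_2\leq\cdots$. Let $\cE$ be the space of their finite complex linear combinations. Functions in $\cE$ are smooth in $\overline\Omega$ and vanish on $\partial\Omega$. Weyl's law, the Poincar\'e inequality and elliptic regularity give
\begin{equation}
\lambda_j\geq cj^{2/n},\qquad\|u\|_{H^1(\Omega)}\leq C\|A^{1/2}u\|,\qquad\|\cC u\|_{L^2(\partial\Omega)}\leq C\|Au\|
\label{basic}
\end{equation}
for $u\in\cE$.

Solutions of (\ref{heat}) are understood by transposition. This means that the coefficients $y_j(t)=\int_\Omega y(t)e_j\,dx$ solve
\begin{equation}
y_j'=(M-\lambda_j)y_j-B\int_\Gamma f\,\cC e_j\,d\sigma.
\label{ode}
\end{equation}
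Set $\cA=A-M^*$ on $\cE^N$. By an \emph{adjoint solution} we mean a function
$$\varphi(t)=e^{-t\cA}\varphi(0)=\sum_j\varphi_j(t)e_j,\qquad\varphi(0)\in\cE^N.$$
Differentiating $y_j(t)\cdot\varphi_j(T-t)$ and summing over $j$, we find that
\begin{equation}
\sum_jy_j(T)\cdot\varphi_j(0)=\int_\Omega y_0\cdot\varphi(T)\,dx-\int_0^T\!\!\int_\Gamma f(T-t)\cdot B^*\cC\varphi(t)\,d\sigma dt.
\label{dual}
\end{equation}
Every $\phi$ as in (b) belongs to $\cE^N$, because $\lambda_j-z$ is an eigenvalue of $M^*$ for only finitely many $j$. Thus (b) says that no eigenvector $\phi$ of $\cA$ satisfies $B^*\cC\phi=0$ on $\Gamma$.

We begin with the analytic continuation. Let $Z=\Omega\times(-1,1)^k$. Consider a homogeneous system with constant coefficients in $Z$, elliptic in the sense of Agmon, Douglis and Nirenberg. Impose homogeneous Dirichlet conditions on $\partial\Omega\times(-1,1)^k$, and assume that they satisfy the complementing condition. Let $\mathcal S$ be the Banach space of solutions in the natural Sobolev class on $Z$. This class is $H^{2m}$ for a scalar equation of order $2m$, and $H^2\times H^1$ for a system of Stokes type. Every $U\in\mathcal S$ is real analytic in $\overline\Omega\times(-1,1)^k$, see \cite{ADN}, \cite{MN} and \cite[Section 6.6]{Mo}. This qualitative theorem implies a uniform estimate.

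\begin{lemma}
There is a constant $C$ such that, for all $U\in\mathcal S$ and all multi-indices $\alpha$,
$$\sup_{x\in\Omega}|\partial_x^\alpha U(x,0)|\leq C^{|\alpha|+1}|\alpha|!\,\|U\|_{\mathcal S}.$$
\label{baire}
\end{lemma}

\begin{proof}
For $K\in\mathbb N$, let $F_K$ be the set of $U\in\mathcal S$ with $|\partial_x^\alpha U(x,0)|\leq K^{|\alpha|+1}|\alpha|!$ for all $x\in\Omega$ and all $\alpha$. It is closed by interior elliptic estimates. Since $U(\cdot,0)$ is analytic on the compact set $\overline\Omega$, the sets $F_K$ cover $\mathcal S$. By Baire's theorem one of them has an interior point. Being convex and symmetric, it contains a ball centered at $0$. The estimate follows by homogeneity.
\end{proof}

The next statement is the continuation estimate of \cite[Proposition 1 and Remark 1]{LZ}, written in terms of derivatives.

\begin{proposition}
For all $j$ and $\alpha$,
\begin{equation}
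\|\partial^\alpha e_j\|_{L^\infty(\Omega)}\leq C^{|\alpha|+1}|\alpha|!\,e^{C\sqrt{\lambda_j}}.
\label{analytic}
\end{equation}
\label{pro1}
\end{proposition}

\begin{proof}
The lifted function $U(x,s)=e^{\sqrt{\lambda_j}\,s}e_j(x)$ is harmonic in $Z=\Omega\times(-1,1)$ and vanishes on the lateral boundary. This problem does not depend on $j$. Since $\|U\|_{H^2(Z)}\leq Ce^{C\sqrt{\lambda_j}}$, Lemma \ref{baire} gives (\ref{analytic}).
\end{proof}

Let $\cD u=(x-x_0)\cdot\nabla u+\frac n2u$. For $u\in\cE$ we have $\re\langle u,\cD u\rangle=0$, since $u=0$ on $\partial\Omega$. We also have
\begin{equation}
2\|A^{1/2}u\|^2\leq2\re\langle Au,\cD u\rangle+\int_{\partial\Omega}(x-x_0)\cdot\nu\,|\cC u|^2\,d\sigma.
\label{rellich}
\end{equation}
For the Laplacian equality holds, and this is Rellich's identity. It is the case $m=1$ of Lemma \ref{polyrel} below.

In the rest of this section we use no property of $A$ and $\cC$ other than (\ref{basic}), (\ref{analytic}), (\ref{rellich}), the vanishing of $\cE$ on $\partial\Omega$, and the fact that $\cC$ is a differential expression with analytic coefficients. The functions $e_j$ may be vector valued. This will allow us to reuse the arguments in Sections 3 and 4.

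To move along the boundary we need the following result, see \cite{V}, \cite{AE} and \cite[Theorem 4]{AEWZ}.

\begin{lemma}
Let $g$ be real analytic in a ball $\mathbb B_{2R}\subset\mathbb R^d$, with $|\partial^\alpha g|\leq G\,|\alpha|!\,(\varrho R)^{-|\alpha|}$ there for all $\alpha$. Let $E\subset\mathbb B_R$ have positive measure. Then
$$\|g\|_{L^\infty(\mathbb B_R)}\leq C\|g\|_{L^1(E)}^\theta G^{1-\theta},$$
where $C$ and $\theta\in(0,1)$ depend only on $d$, $\varrho$, $R$ and $|E|$.
\label{small}
\end{lemma}

\begin{proposition}
There are constants $C$ and $\theta\in(0,1)$ such that, for every adjoint solution and every $0<t\leq1$,
\begin{equation}
\|B^*\cC\varphi(t)\|_{L^\infty(\Sigma)}\leq Ce^{C/t}\|B^*\cC\varphi(t)\|_{L^1(\Gamma)}^\theta\|\varphi(0)\|^{1-\theta}.
\label{along}
\end{equation}
\label{pro2}
\end{proposition}

\begin{proof}
We have $|\varphi_j(t)|\leq Ce^{-\lambda_jt}\|\varphi(0)\|$ and $C\sqrt{\lambda_j}\leq\lambda_jt/2+C^2/(2t)$. Moreover $\sum_je^{-\lambda_jt/2}\leq Ct^{-n/2}$ by (\ref{basic}). Summing (\ref{analytic}) therefore yields
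\begin{equation}
\|\partial^\alpha\varphi(t)\|_{L^\infty(\Omega)}\leq C^{|\alpha|}|\alpha|!\,G,\qquad G=Ce^{C/t}\|\varphi(0)\|.
\label{smooth}
\end{equation}
Thus $\varphi(t)$ extends holomorphically to a fixed complex neighborhood of $\overline\Omega$, where it is bounded by $CG$. Cover $\Sigma$ by finitely many analytic coordinate balls whose doubles also lie in charts. In each of them, the real and imaginary parts of the components of $B^*\cC\varphi(t)$ satisfy the hypothesis of Lemma \ref{small}, with the bound $CG$ and a fixed $\varrho$.

In each component of $\Sigma$, one of the balls meets $\Gamma$ in a set of positive measure. We apply Lemma \ref{small} in this ball first. Every other ball of that component is joined to it by a chain of overlapping balls, and we apply the lemma successively with $E$ equal to the overlaps. Since $\|B^*\cC\varphi(t)\|_{L^1(\Gamma)}\leq CG$, the finitely many exponents obtained can be replaced by the smallest one. This proves (\ref{along}).
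\end{proof}

We next prove observability from $\Sigma$, starting with the wave equation. Let $u(\tau)$ be a smooth, compactly supported function of $\tau\in\mathbb R$ with values in a finite dimensional subspace of $\cE$. Then
$$\int\re\langle u'',\cD u\rangle\,d\tau=-\int\re\langle u',\cD u'\rangle\,d\tau=0.$$
Hence we may replace $Au$ by $u''+Au$ after integrating (\ref{rellich}) in $\tau$. Using (\ref{geo}), the bound $\|\cD u\|\leq C\|A^{1/2}u\|$ and Young's inequality, we obtain a constant $C_0$ such that
\begin{equation}
\int\|A^{1/2}u\|^2\,d\tau\leq C_0\int\|\cC u\|^2_{L^2(\Sigma)}\,d\tau+C_0\int\|u''+Au\|^2\,d\tau.
\label{mult}
\end{equation}
The following lemma shows that the last term can be absorbed for each high mode of the coupled system. Fix a nonzero real function $\chi\in C_0^\infty(-1,1)$. Recall that $\cos(\tau\sqrt z)$ is entire in $z$, so it is defined for every matrix $z$.

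\begin{lemma}
Assume (\ref{kalman}). There are $L\geq1$, $\lambda_*>\max(1,\lambda_1)$ and $c>0$ with the following property. For $\lambda\geq\lambda_*$ and $v\in\mathbb C^N$, the function
$$w(\tau)=\chi(\tau/L)\,B^*\cos\big(\tau\sqrt{\lambda-M^*}\big)v$$
satisfies
\begin{equation}
\lambda\int|w|^2\,d\tau-C_0\int|w''+\lambda w|^2\,d\tau\geq c\lambda^{2-N}|v|^2.
\label{mode}
\end{equation}
Moreover, the matrices $\cos(\tau\sqrt{\lambda-M^*})$ are uniformly bounded for $|\tau|\leq L$ and $\lambda\geq\lambda_*$.
\label{onemode}
\end{lemma}

\begin{proof}
In this proof $\|\cdot\|_2$ is the norm of $L^2(\mathbb R)$. Consider the solutions $g:\mathbb R\to\mathbb C^{N'}$ of all equations $P(d/ds)g=0$, where $P$ is monic of degree $N$ and has its roots in the closed unit disc. Those with $\sum_{k<N}|g^{(k)}(0)|=1$ form a compact subset of $C^2[-1,1]$. None of them satisfies $\chi g=0$, since they are analytic. Hence all such solutions satisfy
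\begin{equation}
\|(\chi g)'\|_2+\|(\chi g)''\|_2+\sum_{k<N}|g^{(k)}(0)|\leq C_1\|\chi g\|_2,
\label{equiv}
\end{equation}
where $C_1$ depends only on $N$, $N'$ and $\chi$. We fix $L\geq\max(1,4C_1)$ with $9C_0C_1^2L^{-2}\leq1/16$.

Let $\omega=\sqrt\lambda$. For large $\lambda$, the binomial series gives
$$\sqrt{\lambda-M^*}=\omega-\frac{K_\lambda}{2\omega},\qquad K_\lambda\to M^*\quad\mbox{as }\lambda\to\infty.$$
By (\ref{kalman}), we can choose $\lambda_*$ so large that, for $\lambda\geq\lambda_*$,
$$L|K_\lambda|\leq2\omega\qquad\mbox{and}\qquad\sum_{k<N}|B^*K_\lambda^kv|\geq c|v|\quad\mbox{for all }v.$$
The first inequality gives the last assertion of the lemma. Now write
$$w=\tfrac12\big(e^{i\omega\tau}b_++e^{-i\omega\tau}b_-\big),\qquad b_\pm(\tau)=(\chi g_\pm)(\tau/L),\qquad g_\pm(s)=B^*e^{\mp isLK_\lambda/(2\omega)}v.$$
By the Cayley--Hamilton theorem, (\ref{equiv}) applies to $g_\pm$. With $X^2=\|b_+\|_2^2+\|b_-\|_2^2$, we get
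$$\|b_\pm'\|_2\leq\frac{C_1X}L,\qquad\|b_\pm''\|_2\leq\frac{C_1X}{L^2},\qquad X\geq c\sum_{k<N}(2\omega)^{-k}|B^*K_\lambda^kv|\geq c\,\omega^{1-N}|v|.$$
An integration by parts shows that $|\int e^{2i\omega\tau}b_+\cdot\overline{b_-}\,d\tau|\leq C_1X^2/(\omega L)\leq X^2/4$. Therefore $\|w\|_2^2\geq X^2/8$. On the other hand,
$$w''+\lambda w=\tfrac12\sum_\pm e^{\pm i\omega\tau}(b_\pm''\pm2i\omega b_\pm'),$$
so $\|w''+\lambda w\|_2\leq3C_1\omega X/L$. By the choice of $L$, the left side of (\ref{mode}) is at least $\lambda X^2/16\geq c\lambda^{2-N}|v|^2$.
\end{proof}

Condition (b) implies (\ref{kalman}). Indeed, if (\ref{kalman}) fails, then $M^*$ has an eigenvector $v$ with $B^*v=0$, and $\phi=ve_1$ violates (b). So under (b) we may use the number $L$ of Lemma \ref{onemode}. For $a=\sum a_je_j\in\cE^N$ and an integer $q\geq0$, set
$$[a]_q=\max_{0\leq l\leq q}\ \max_{|\tau|\leq L}\big\|\partial_\tau^lB^*\cC\cos(\tau\sqrt{\cA})a\big\|_{L^2(\Sigma)}.$$

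\begin{lemma}
Assume (b). There are $q$ and $C$ such that $\|a\|\leq C[a]_q$ for all $a\in\cE^N$.
\label{wave}
\end{lemma}

\begin{proof}
Suppose first that $a_j=0$ whenever $\lambda_j<\lambda_*$. Apply (\ref{mult}) to the components of $\chi(\tau/L)B^*\cos(\tau\sqrt{\cA})a$. The two interior terms are sums over $j$, by orthogonality. Hence (\ref{mode}) gives
\begin{equation}
\sum_j\lambda_j^{2-N}|a_j|^2\leq C[a]_0^2.
\label{high}
\end{equation}

Now let $a$ be arbitrary. Let $Q(z)=\prod(z-\zeta)^{N+1}$, where $\zeta$ runs over the eigenvalues of the finitely many matrices $\lambda_j-M^*$ with $\lambda_j<\lambda_*$. Then $Q(\lambda_j-M^*)=0$ for these $j$, so (\ref{high}) applies to $Q(\cA)a$. Since
$$\cos(\tau\sqrt{\cA})Q(\cA)a=Q(-\partial_\tau^2)\cos(\tau\sqrt{\cA})a,$$
we have $[Q(\cA)a]_0\leq C[a]_q$ with $q=2\deg Q$. Choose $J$ such that, for $j>J$, we have $\lambda_j\geq\lambda_*$ and $|Q(\lambda_j-M^*)v|\geq\frac12\lambda_j^{N+1}|v|$ for all $v$. Write $a=a'+a''$, where $a'$ contains the modes $j\leq J$. Then (\ref{high}) yields
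$$\|Aa''\|\leq C[a]_q.$$
By (\ref{basic}) and the last assertion of Lemma \ref{onemode}, $[a'']_0\leq C\|Aa''\|$. Consequently $[a']_0\leq[a]_0+[a'']_0\leq C[a]_q$.

It remains to see that $[\,\cdot\,]_0$ is a norm on the finite dimensional space of modes $j\leq J$. Its kernel is invariant under $\cA$, as one sees by differentiating twice in $\tau$. If the kernel were nonzero, it would contain an eigenvector $\phi$ of $\cA$. Taking $\tau=0$ would give $B^*\cC\phi=0$ on $\Sigma$, contrary to (b). Thus $\|a'\|\leq C[a']_0$, and the lemma follows.
\end{proof}

We transfer this estimate to the parabolic system by a kernel of the type introduced in \cite{EZ}. Fix $T_0\in(0,1]$ such that $|e^{-sM^*}-I|\leq1/2$ for $0\leq s\leq T_0$.

\begin{proposition}
Assume (b). For every adjoint solution and every $0<T\leq T_0$,
\begin{equation}
\|\varphi(T)\|\leq Ce^{C/T}\int_0^T\|B^*\cC\varphi(t)\|_{L^2(\Sigma)}\,dt.
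\label{whole}
\end{equation}
\label{pro3}
\end{proposition}

\begin{proof}
Let $\beta=3(L+1)^2$ and
$$\rho(t)=\exp\Big(-\frac\beta t-\frac\beta{T-t}\Big),\qquad k(t,\tau)=\sum_{l\geq0}\frac{(-1)^l\tau^{2l}}{(2l)!}\rho^{(l)}(t).$$
For $0<t<T$ put $d=\min(t,T-t)$. On the disc $|z-t|\leq d/2$, the real parts of $1/z$ and $1/(T-z)$ are positive, and one of them is at least $2/(3d)$. Cauchy's estimate gives $|\rho^{(l)}(t)|\leq l!\,(2/d)^le^{-2\beta/(3d)}$. As $(l!)^2\leq(2l)!$, it follows that
$$|k(t,\tau)|\leq e^{2|\tau|^2/d-2\beta/(3d)}\leq1\qquad\mbox{for }\tau\in\mathbb C,\ |\tau|\leq L+1.$$
Hence $|\partial_\tau^lk(t,\tau)|\leq l!$ for $|\tau|\leq L$.

Let $a=\int_0^T\rho(t)\varphi(t)\,dt$. All derivatives of $\rho$ vanish at $0$ and $T$, so $\cA^la=\int_0^T\rho^{(l)}\varphi\,dt$. Therefore
$$\cos(\tau\sqrt{\cA})a=\int_0^Tk(t,\tau)\varphi(t)\,dt,$$
and Lemma \ref{wave} gives $\|a\|\leq C\int_0^T\|B^*\cC\varphi(t)\|_{L^2(\Sigma)}\,dt$. Finally,
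$$a_j=\int_0^T\rho(t)e^{\lambda_j(T-t)}e^{-(T-t)M^*}\,dt\ \varphi_j(T).$$
By the choice of $T_0$,
$$|a_j|\geq\frac12\int_0^T\rho(t)e^{\lambda_j(T-t)}\,dt\,|\varphi_j(T)|\geq\frac T4e^{-8\beta/T}|\varphi_j(T)|.$$
Summing the squares proves (\ref{whole}).
\end{proof}

We can now combine Propositions \ref{pro2} and \ref{pro3}.

\begin{proof}[Proof of Theorem \ref{th1}]
Clearly (c) implies (a). Assume (a), and let $\phi$ be as in (b). Apply (\ref{dual}) to $\varphi(t)=e^{-zt}\phi$ and a null control for $y_0$. This gives $\int_\Omega y_0\cdot\phi\,dx=0$ for every $y_0$, so $\phi=0$. Thus (a) implies (b).

Assume (b). For an adjoint solution, write
$$I(t_1,t_2)=\int_{t_1}^{t_2}\|B^*\cC\varphi(t)\|_{L^1(\Gamma)}\,dt.$$
Let $0<h\leq T_0$. We apply Proposition \ref{pro3} on the interval $(h/2,h)$, and Proposition \ref{pro2} at each time in this interval. By H\"older's inequality and translation in time,
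$$\|\varphi(t+h)\|\leq e^{C/h}I(t,t+h)^\theta\|\varphi(t)\|^{1-\theta}\qquad\mbox{for all }t\geq0.$$
Young's inequality then gives a constant $C_2$ such that
$$\|\varphi(t+h)\|\leq e^{-1/h}\|\varphi(t)\|+e^{C_2/h}I(t,t+h).$$
Let $T\leq T_0$ and $r=C_2/(C_2+1)$. Put $t_k=r^kT$ and $h_k=t_k-t_{k+1}$. Since $(C_2+1)/h_k=C_2/h_{k+1}$, the last inequality implies
$$e^{-C_2/h_k}\|\varphi(t_k)\|-e^{-C_2/h_{k+1}}\|\varphi(t_{k+1})\|\leq I(t_{k+1},t_k).$$
Summing over $k\geq0$, we arrive at
\begin{equation}
\|\varphi(T)\|\leq e^{C/T}\int_0^T\!\!\int_\Gamma|B^*\cC\varphi|\,d\sigma dt.
\label{obs}
\end{equation}

Given $y_0$, consider the map $B^*\cC\varphi\mapsto\int_\Omega y_0\cdot\varphi(T)\,dx$, where $\varphi$ runs over the real adjoint solutions. By (\ref{obs}), it is a well defined linear functional on a subspace of $L^1(\Gamma\times(0,T))$, with norm at most $e^{C/T}\|y_0\|$. By the Hahn--Banach theorem it is represented by a function $f(T-t)$ satisfying (\ref{cost}). Then (\ref{dual}) shows that $y_j(T)=0$ for all $j$. If $T>T_0$, we use the control for the time $T_0$ and extend it by zero. This proves (c).
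\end{proof}

For a single equation, (b) always holds:
\begin{equation}
u\in\cE,\quad Au=\lambda u,\quad\cC u=0\ \mbox{a.e. on }\Gamma\qquad\Longrightarrow\qquad u=0.
\label{unique}
\end{equation}
Indeed, $\cC u$ is analytic, so it vanishes on $\Sigma$. Also $\re\langle Au,\cD u\rangle=0$. Thus (\ref{rellich}) and (\ref{geo}) give $A^{1/2}u=0$. This leads to an algebraic criterion for systems.

\begin{corollary}
Suppose that $\lambda_i-\lambda_j\neq\gamma-\gamma'$ for all $i,j$ and all distinct eigenvalues $\gamma,\gamma'$ of $M$. This holds, for instance, if $M$ has only one eigenvalue. Then (\ref{heat}) is null controllable at every time if and only if (\ref{kalman}) holds.
\label{cor1}
\end{corollary}

\begin{proof}
We have seen that (b) implies (\ref{kalman}). Conversely, assume (\ref{kalman}) and let $\phi=\sum\phi_je_j$ be as in (b). Then $M^*\phi_j=(\lambda_j-z)\phi_j$. By the hypothesis, all $j$ with $\phi_j\neq0$ have the same eigenvalue $\lambda_j$. So (\ref{unique}) applies to each component of $B^*\phi$ and gives $B^*\phi_j=0$. Hence $B^*(M^*)^k\phi_j=0$ for all $k$, and $\phi_j=0$ by (\ref{kalman}).
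\end{proof}

\begin{remark}
Resonances can really obstruct controllability. In a ball, take two radial eigenfunctions $e_i$, $e_j$ with $\lambda_i\neq\lambda_j$, and let $M=\mathrm{diag}(\lambda_i,\lambda_j)$, $B=(1,1)^*$. Then (\ref{kalman}) holds, but (b) fails for $z=0$ because $\partial_\nu e_i$ and $\partial_\nu e_j$ are constants. On the other hand, (\ref{high}) uses only (\ref{kalman}). It shows that, under (\ref{kalman}), condition (b) has to be checked for only finitely many $z$.
\end{remark}

\section{Tangential controllability of the Stokes system}
In this section $A$ is the Stokes operator on $H$ with the no-slip condition, and $\cC u=\partial_\nu u|_{\partial\Omega}$. Thus $Au=-\triangle u+\nabla p$ for $u\in\cE$, with a smooth pressure $p$. The estimates (\ref{basic}) follow from the min-max principle and the regularity theory of the Stokes problem \cite{T}. Since $u=0$ on $\partial\Omega$, we have
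\begin{equation}
\cC u\cdot\nu=\dv u=0\quad\mbox{on }\partial\Omega.
\label{tangent}
\end{equation}

We first need the analytic continuation. The function $e^{\sqrt\lambda\,s}e_j(x)$ satisfies a system which is not elliptic, because no derivative of the pressure in $s$ appears in it. We therefore add two variables, as in \cite{LZ}, and also two components of the velocity.

\begin{proposition}
The eigenfunctions of the Stokes operator satisfy (\ref{analytic}).
\label{pro4}
\end{proposition}

\begin{proof}
Let $e=e_j$ and $\mu=\sqrt{\lambda_j}$, so that $-\triangle e+\nabla p=\mu^2e$ with $\int_\Omega p\,dx=0$. Let $w$ solve $\triangle w=\mu p$ in $\Omega$ and $w=0$ on $\partial\Omega$. For $X=(x,s_1,s_2)\in Z=\Omega\times(-1,1)^2$, set
$$V=e^{\mu(s_1+is_2)}\big(e(x),w(x),iw(x)\big),\qquad P=e^{\mu(s_1+is_2)}p(x).$$
The exponential factor is harmonic in $(s_1,s_2)$. Hence
\begin{equation}
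\left\{\begin{array}{ll}
-L_kV_k+\partial_{X_k}P=0\quad&\mbox{in }Z,\quad1\leq k\leq n+2,\medskip\\
\dv_XV=0&\mbox{in }Z,\medskip\\
V=0&\mbox{on }\partial\Omega\times(-1,1)^2,
\end{array}\right.
\label{lifted}
\end{equation}
where $L_k=\triangle_X+\partial_{s_1}^2$ for $k\leq n$, and $L_k=\triangle_X$ for $k=n+1,n+2$. This problem does not contain $\mu$.

We give (\ref{lifted}) the same weights as the Stokes system. If $\ell_k(\xi)$ is the symbol of $-L_k$, then the determinant of the principal symbol is
$$\Big(\prod_k\ell_k(\xi)\Big)\sum_k\frac{\xi_k^2}{\ell_k(\xi)}>0\qquad\mbox{for real }\xi\neq0.$$
So the system is elliptic, and properly so since $n+2\geq3$. To check the complementing condition, take a solution in a half-space which has a nonzero tangential frequency, decays in the normal direction, and satisfies $V=0$ on the boundary. Multiply the $k$-th equation by $\overline{V_k}$, sum over $k$, and integrate along the normal. The pressure term vanishes because $\dv_XV=0$. Each $-L_k$ is a real positive definite operator, so $V=0$. Then $\nabla_XP=0$, and $P=0$.

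Finally, $\|e\|_{H^2}+\|p\|_{H^1}\leq C\mu^2$ and $\|w\|_{H^2}\leq C\mu^3$. Thus $\|V\|_{H^2(Z)}+\|P\|_{H^1(Z)}\leq Ce^{C\mu}$, and Lemma \ref{baire} gives (\ref{analytic}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
For $u\in\cE$ we have $\dv\cD u=0$ in $\Omega$. By (\ref{tangent}), also $\cD u\cdot\nu=((x-x_0)\cdot\nu)\,\cC u\cdot\nu=0$ on $\partial\Omega$. Hence $\langle\nabla p,\cD u\rangle=0$. As $\|A^{1/2}u\|=\|\nabla u\|$, Rellich's identity for the components of $u$ gives (\ref{rellich}).

All the properties used in Section 2 are now verified. We take $N=1$, $M=0$ and $B=1$, so that (b) holds by (\ref{unique}). Testing (\ref{stokes}) with $e_j$ and using $f\cdot\nu=0$, we see that its solution is given by
\begin{equation}
y_j'=-\lambda_jy_j-\int_\Gamma f\cdot\cC e_j\,d\sigma,
\label{odeS}
\end{equation}
which is (\ref{ode}). The proof of Theorem \ref{th1} provides a vector field $f$ satisfying (\ref{cost}) for which all $y_j(T)$ vanish. By (\ref{tangent}), replacing $f$ by its tangential part does not change (\ref{odeS}). This completes the proof.
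\end{proof}

The bound (\ref{cost}) is strong enough to absorb a quadratic nonlinearity. We use an iteration of the kind found in \cite{ACU}. For a time interval $\mathcal I$, let
$$\mathcal X(\mathcal I)=L^2(\mathcal I;H^2(\Omega))\cap H^1(\mathcal I;L^2(\Omega))\cap C(\overline{\mathcal I};H^1(\Omega)),$$
with the sum of the three norms.

\begin{corollary}
Let $n=2$ or $3$, and let $\Gamma$ be relatively open. For every $T>0$ there is $\varepsilon>0$ with the following property. If $y_0\in H\cap H^1_0(\Omega)^n$ and $\|y_0\|_{H^1}\leq\varepsilon$, then there are a tangential field $f\in H^1(0,T;H^2(\partial\Omega))$, supported in $\Gamma$, and a solution $y\in\mathcal X(0,T)$ of
$$\partial_ty-\triangle y+(y\cdot\nabla)y+\nabla\pi=0,\qquad\dv y=0,\qquad y|_{\partial\Omega}=f,$$
such that $y(0)=y_0$ and $y(T)=0$.
\label{cor2}
\end{corollary}

\begin{proof}
We first regularize the linear controls. Choose $\eta\in C_0^\infty(\Gamma)$ equal to $1$ on an open set $\Gamma'$ which meets every component of $\Sigma$. By interpolation on $\partial\Omega$ and (\ref{smooth}),
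$$\|\cC\varphi(t)\|_{L^1(\Gamma')}\leq C\|\eta\,\cC\varphi(t)\|_{L^2}\leq Ce^{C/t}\|\eta\,\cC\varphi(t)\|_{H^{-2}}^{1/2}\|\varphi(0)\|^{1/2}.$$
So (\ref{along}), applied with $\Gamma'$, remains true with $\|\eta\,\cC\varphi(t)\|_{H^{-2}(\partial\Omega)}$ in place of the $L^1$ norm and with $\theta/2$ in place of $\theta$. The proof of (\ref{obs}) goes through with this norm. By duality, for $h\leq T_0$ we obtain tangential null controls in $L^2(0,h;H^2(\partial\Omega))$, supported in $\Gamma$, with norm at most $Ce^{C/h}\|y_0\|$.

By (\ref{odeS}), $f$ is a null control for $y_0$ exactly when
$$\int e^{\lambda_jt}\int_\Gamma f(t)\cdot\cC e_j\,d\sigma dt=y_j(0)\quad\mbox{for all }j.$$
Take $0\leq\kappa\in C_0^\infty(0,h/2)$ with $\int\kappa=1$ and $\int|\kappa'|\leq C/h$. Put $\kappa_j=\int\kappa(t)e^{\lambda_jt}\,dt\geq1$. Let $f_1$ be the above null control on $(0,h/2)$ for the initial value $\sum\kappa_j^{-1}y_j(0)e_j$, extended by zero. Then the convolution $f=\kappa*f_1$ is a null control for $y_0$ on $(0,h)$. It belongs to $H^1_0(0,h;H^2(\partial\Omega))$, with norm at most $Ce^{C/h}\|y_0\|$.

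Let $y^\ell$ be the corresponding solution of (\ref{stokes}). Subtract from it the stationary Stokes flow with boundary value $f(t)$, and apply the energy estimates for strong solutions \cite{T}. This gives
$$\|y^\ell\|_{\mathcal X(0,h)}\leq Ce^{C/h}\|y_0\|_{H^1},\qquad y^\ell(h)=0.$$
For $n\leq3$ we have $\|(u\cdot\nabla)v\|_{L^2(\Omega\times(0,h))}\leq C\|u\|_{\mathcal X}\|v\|_{\mathcal X}$, with $C$ independent of $h$. If $\|y^\ell\|_{\mathcal X}$ is below a fixed constant, the contraction principle therefore yields a Navier--Stokes solution $y$ with the same initial and boundary values, and $\|y-y^\ell\|_{\mathcal X}\leq C\|y^\ell\|_{\mathcal X}^2$. Consequently there is $C_3$ such that, whenever $e^{C_3/h}\|y_0\|_{H^1}\leq1$, we have $y(h)\in H\cap H_0^1(\Omega)^n$ and
$$\|y(h)\|_{H^1}\leq e^{C_3/h}\|y_0\|_{H^1}^2,\qquad\|y\|_{\mathcal X(0,h)}+\|f\|_{H^1(0,h;H^2)}\leq e^{C_3/h}\|y_0\|_{H^1}.$$

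We repeat this step on consecutive intervals of lengths $h_k=(3/4)^kh_0$, where $h_0=\min(T,T_0)/4$, and take $\varepsilon=e^{-2C_3/h_0}$. If the $H^1$ norm of the state at the start of the $k$-th interval is at most $e^{-2C_3/h_k}$, then at its end it is at most $e^{-3C_3/h_k}\leq e^{-2C_3/h_{k+1}}$. So the construction continues indefinitely. The norms of $y$ and $f$ on the $k$-th interval are at most $e^{-C_3/h_k}$, which is summable. The solution reaches zero at the time $\sum h_k\leq T$, and we extend $y$ and $f$ by zero.
\end{proof}

\section{Boundary controllability of polyharmonic heat equations}
Finally, let $A=(-\triangle)^m$ with domain $H^{2m}(\Omega)\cap H^m_0(\Omega)$, and let $\cC u=\partial_\nu^mu|_{\partial\Omega}$. Here $\|A^{1/2}u\|=\|\nabla^mu\|$, where $\nabla^mu$ is the full tensor of derivatives of order $m$. We have $\lambda_j\geq cj^{2m/n}$ and $\|u\|_{H^{2m}}\leq C\|Au\|$, so (\ref{basic}) holds. The Rellich identity for this operator is classical. We include the proof, since it matters that only $\cC u$ appears on the boundary.

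\begin{lemma}
For $m\geq1$ and $u\in\cE$,
$$2m\|\nabla^mu\|^2=2\re\langle Au,\cD u\rangle+\int_{\partial\Omega}(x-x_0)\cdot\nu\,|\cC u|^2\,d\sigma.$$
\label{polyrel}
\end{lemma}

\begin{proof}
Write $b=(x-x_0)\cdot\nu$ and $v=\cD u$, so that $\nabla^lv=(\cD+l)\nabla^lu$. On $\partial\Omega$, the derivatives of $u$ of order less than $m$ vanish, and $\nabla^mu=(\cC u)\,\nu\otimes\cdots\otimes\nu$. Hence, on $\partial\Omega$, we have $\nabla^lv=0$ for $l\leq m-2$ and $\nabla^{m-1}v=b\,\partial_\nu\nabla^{m-1}u$. When we integrate by parts $m$ times, only the first step produces a boundary term:
$$\langle\nabla^mu,\nabla^mv\rangle=\langle Au,v\rangle+\int_{\partial\Omega}b\,|\cC u|^2\,d\sigma.$$
On the other hand, the divergence theorem gives
$$\re\langle\nabla^mu,(\cD+m)\nabla^mu\rangle=m\|\nabla^mu\|^2+\frac12\int_{\partial\Omega}b\,|\cC u|^2\,d\sigma.$$
Comparing the two formulas proves the lemma.
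\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Lemma \ref{polyrel} implies (\ref{rellich}). For the analytic continuation we use a lifting as in \cite[Section 4]{LZ}. Let $\mu=\lambda_j^{1/(2m)}$ and $\zeta=ie^{i\pi/(2m)}$, so that $(-\zeta^2)^m=-1$. The function $U(x,s)=e^{\zeta\mu s}e_j(x)$ solves
$$\left\{\begin{array}{ll}
(-\triangle)^mU+(-\partial_s^2)^mU=0\quad&\mbox{in }Z=\Omega\times(-1,1),\medskip\\
U=\partial_\nu U=\cdots=\partial_\nu^{m-1}U=0\quad&\mbox{on }\partial\Omega\times(-1,1).
\end{array}\right.$$
This is the Dirichlet problem for a strongly elliptic operator, and $\|U\|_{H^{2m}(Z)}\leq Ce^{C\mu}$. Since $\mu\leq1+\sqrt{\lambda_j}$, Lemma \ref{baire} gives (\ref{analytic}).

Testing (\ref{poly}) with $e_j$, and integrating by parts as in Lemma \ref{polyrel}, we find that its solution is given by
$$y_j'=-\lambda_jy_j-\int_\Gamma f\,\cC e_j\,d\sigma.$$
This is (\ref{ode}) with $N=1$, $M=0$ and $B=1$, and (b) holds by (\ref{unique}). The arguments of Section 2 now give (\ref{obs}), and duality gives a null control satisfying (\ref{cost}).
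\end{proof}

\end{document}
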